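\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[vlined,linesnumbered,ruled]{algorithm2e}
\usepackage{enumitem}
\usepackage{cite}
\usepackage{hyperref}

\DeclareMathOperator{\spn}{span}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Raise}{\textsc{Raise}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\chimax}{\chi_{\max}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim*}{Claim}
\newtheorem*{restatedColoring}{Theorem~\ref{thm:coloring}}
\newtheorem*{restatedExistence}{Theorem~\ref{thm:existence}}

\title{A Framework for Coloring the Intersection of Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Partitioning the ground set of a matroid into the fewest independent sets is a classical problem with an exact and efficient solution. Much less is understood when every part has to be independent in each of $k$ matroids. If each matroid on its own can be colored with $\chi$ colors, then topological arguments show that $(2k-1)\chi$ colors suffice for the intersection. The polynomial-time algorithms known to us, however, use $k(k-1)\chi$ or $O(k\chi\log n)$ colors on $n$ elements.
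In this paper, we give a deterministic polynomial-time algorithm that uses at most $4k(\chi-1)+1$ colors, which is best possible up to a constant factor. It builds on an idea from the secretary problem, namely to choose weights under which the optimal sets of the individual matroids overlap. The algorithm handles lists, and it works online with at most one recoloring per element on average. The same framework finds a cheap base of one matroid that is independent in $k$ others, whenever a fractional solution has enough slack. Moreover, by a separate non-constructive argument, we lower the existential bound from $(2k-1)\chi$ to $k\chi$.
\end{abstract}

\section{Introduction}

To color a matroid $M$ is to partition its ground set into independent sets. Edmonds~\cite{edmonds} determined the smallest possible number $\chi(M)$ of parts, and an optimal partition can be found in polynomial time (see~\cite{schrijver}).
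In the \emph{Matroid Intersection Coloring Problem (MICP)} one is given $k$ matroids $M_1,\dots,M_k$ on a common ground set of $n$ elements, and every color class has to be independent in all of them.\footnote{Throughout, $M_1,\dots,M_k$ have no loops, since otherwise no coloring exists. All matroids are accessed through independence oracles.}
Edge coloring of bipartite graphs and the decomposition of digraphs into branchings are special cases with $k=2$, and Rota's basis conjecture is a statement about another such case. Already for $k=2$, an exact solution requires more than polynomially many oracle queries~\cite{berczi_schwarcz}. The natural benchmark is therefore the lower bound $\chimax=\max_j\chi(M_j)$, and the central question is how many colors beyond $\chimax$ are needed.

The strongest general answers come from topology. Aharoni and Berger~\cite{aharoni_berger} proved that $2\chimax$ colors suffice for two matroids, and Berger and Guo~\cite{berger_guo} sharpened this to $\chi(M_1)+\chi(M_2)$. For general $k$, Aharoni, Berger, Guo and Kotlar~\cite{abgk} showed that $(2k-1)\chimax$ colors suffice, even if every element has its own list of colors. Affine planes give instances that need $(k-1)\chimax$ colors, so the dependence on $k$ is linear. None of these proofs gives an efficient algorithm.

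Algorithms have lagged behind. Repeatedly removing a maximal common independent set uses $O(k\chimax\log n)$ colors. The logarithm can be avoided for matroids that reduce to partition matroids~\cite{bsy,imp}, but binary matroids do not admit such reductions~\cite{akko,lmp}. It can also be avoided when all matroids but one are partition matroids~\cite{ampz}. Recently, Arndt, Moseley, Pruhs, Swamy and Zlatin~\cite{ampsz} obtained the first bound for arbitrary matroids that does not depend on $n$. Their algorithm uses $k(k-1)\chimax$ colors, which matches the bound of Aharoni and Berger for $k=2$ but grows quadratically in $k$. To our knowledge, it has remained open whether $O(k\chimax)$ colors can be achieved in polynomial time.

The goal of this work is to answer this question affirmatively. Our starting point is the framework of Feldman, Svensson and Zenklusen~\cite{fsz} for the secretary problem on the intersection of matroids. They modify the weights of the elements so that the optimal sets of the $k$ individual matroids have a large intersection, which allows them to treat each matroid separately. We show that suitable weights make this intersection contain an entire coloring.

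\subsection{Overview of our results and techniques}

Our bounds are stated in terms of the \emph{density} $\rho(M)=\max_{A\neq\varnothing}|A|/r(A)$ of a matroid with rank function $r$. By Edmonds' theorem, $\chi(M)=\lceil\rho(M)\rceil$. The following is our main result.

\begin{theorem}\label{thm:coloring}
Consider $k$ matroids $M_1,\dots,M_k$ on a common set of $n$ elements, and suppose that every element has a list of
\[
C\;\geq\;4\sum_{j=1}^k\bigl(\rho(M_j)-1\bigr)+1
\]
colors. Then, a deterministic polynomial-time algorithm finds a proper coloring from these lists using $O(nkC\log n)$ independence queries. If the elements arrive online in adversarial order, the algorithm maintains a proper coloring with at most $n$ recolorings in total.
\end{theorem}

In particular, $4k(\chimax-1)+1$ colors suffice, and MICP has a $4k$-approximation algorithm. This improves on~\cite{ampsz} for every $k\geq5$. Some instances need $1+\sum_j(\rho(M_j)-1)$ colors, so the bound cannot be lowered by more than a factor of $4$. Moreover, when $k$ is part of the input, a $k^{1-\delta}$-approximation is NP-hard for every $\delta>0$. Both facts are recalled in Appendix~\ref{sec:lower}.

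Let us describe the approach. A coloring is a set of \emph{options} $(e,c)$, one for each element $e$, that is independent in $k$ matroids on the set of all options. Suppose that the options carry weights, and let $\OPT_j$ be a maximum weight independent set of the $j$-th matroid. The \emph{overlap} $W=\bigcap_j\OPT_j$ is always feasible, but it may well be empty. In~\cite{fsz}, the greedy algorithm is run on a random sample, and only the \emph{greedy-relevant} elements keep their weight; these are the elements that greedy would pick if they were added to the sample. The overlap then carries an $\Omega(1/k^2)$ fraction of the optimal weight in expectation.

A fraction is not enough for us, because the overlap has to contain an option of \emph{every} element. We keep two features of~\cite{fsz}: the solution is the overlap of $k$ optimal sets that are maintained independently of each other, and weight is given only to options that are greedy-relevant. The random sample is replaced by a deterministic sequence of weight increases. In each matroid, an option has a threshold above which it becomes greedy-relevant, and we call the sum of these thresholds its \emph{price}. Whenever an element has no option in the overlap, we give its cheapest option a weight of one plus twice its price.

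An option that is pushed out of one optimal set stays in the others, where it takes up room without being of use. Elements of this kind also have to be controlled in the analysis of~\cite{fsz}. For us, keeping them has a crucial benefit: the price of an option never drops while it waits to be raised. This lets us compare two estimates. Because we bid twice the price, the overlap retains more than half of all the weight that was ever handed out. Because the lists are long, the cheapest prices are small, and the overlap has weight at most $n$ plus half of that total. The two estimates are compatible only during the first $2n$ steps.

The argument uses little about colorings, and it extends to the following rounding theorem. Here $P(M)$ denotes the matroid polytope of $M$.

\begin{theorem}\label{thm:base}
Consider matroids $M_0,M_1,\dots,M_k$ on a common ground set. Suppose that some point $x$ of the base polytope of $M_0$ satisfies $x\in\alpha_jP(M_j)$ for $j=1,\dots,k$, where $\sum_j\alpha_j\leq\frac14$. Then, a deterministic polynomial-time algorithm, which does not need to know $x$, finds a base of $M_0$ that is independent in $M_1,\dots,M_k$. Given $x$, nonnegative costs $c$ and $\varepsilon\in(0,1]$, such a base of cost at most $(2+\varepsilon)\,c^\top x$ can be found in time polynomial in the input size and $1/\varepsilon$.
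\end{theorem}

Section~\ref{sec:general} proves this in a more general form, in which the number of matroids is arbitrary and only those containing a given element are counted. For a partition matroid $M_0$ we also show that the condition only has to hold on average over each class. In that form, the constant $\frac14$ is optimal.

Finally, we complement our algorithm with a sharper existential bound. Its proof is spectral and does not use the framework above.

\begin{theorem}\label{thm:existence}
Consider $k$ matroids $M_1,\dots,M_k$ on a common ground set. If every element has a list of at least $\sum_{j=1}^k\rho(M_j)$ colors, then there is a proper coloring from these lists. In particular, $\sum_{j=1}^k\chi(M_j)\leq k\chimax$ colors suffice.
\end{theorem}

This extends the theorem of Berger and Guo~\cite{berger_guo} to all $k$. It replaces the factor $2k-1$ of~\cite{abgk} by $k$, whereas $k-1$ is necessary for infinitely many $k$. We do not know how to reach this bound in polynomial time, and a factor of up to $4$ remains between Theorems~\ref{thm:coloring} and~\ref{thm:existence}.

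\subsection{Further related work}

Letting a new element replace old ones only if it is at least twice as heavy is a standard rule in streaming and buyback algorithms for matchings and matroid intersection~\cite{feigenbaum,badanidiyuru,chakrabarti_kale}. Garg, Jordan and Svensson~\cite{gjs} maintain a separate greedy solution in each matroid and compare the weight of an element with the sum of its thresholds. Blikstad and Tu~\cite{blikstad_tu} adjust weights in an auction until the optimal bases of two matroids overlap substantially. Our prices and our bidding rule are borrowed from this line of work. Its aim is to approximate a maximum weight or maximum size solution, whereas we use weights as a device for reaching exact feasibility.

Theorem~\ref{thm:base} is related to the iterative refinement method of Linhares, Olver, Swamy and Zenklusen~\cite{losz}. Their method needs no slack in $x$, but returns a base that is only approximately independent in $M_1,\dots,M_k$. For transversals in graphs and hypergraphs, local search algorithms were given by Annamalai~\cite{annamalai} and by Graf and Haxell~\cite{graf_haxell}. The constant $\frac14$ appears in a theorem of Wanless and Wood~\cite{wanless_wood} on independent transversals, which Groenland, Kaiser, Treffers and Wales~\cite{gktw} showed to be tight.

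The spectral method behind Theorem~\ref{thm:existence} is due to Aharoni, Berger and Meshulam~\cite{abm}, who obtained the factor $k$ for matchings in $k$-uniform hypergraphs. Our proof combines it with two known principles. The first is Lew's bound on the spectral gap of an intersection of complexes in terms of the individual gaps~\cite{lew}. The second is the description by Kook, Reiner and Stanton~\cite{krs} of the Laplacian spectrum of a matroid in terms of its flats. We have not seen the consequence for colorings recorded, and we give a short direct proof.

Online selection over matroids has itself advanced considerably since~\cite{fsz}; see Singla's proof of the matroid secretary conjecture~\cite{singla} and the contention resolution schemes of MacRury, Nuti and Vondr\'ak~\cite{mnv}. These select each relevant element with a good probability, while a coloring has to accommodate all elements at once.

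\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:overlap} introduces the operation that moves an element into the overlap, and proves the two inequalities on which all our algorithms rest. Section~\ref{sec:coloring} derives Theorem~\ref{thm:coloring}. Section~\ref{sec:general} treats bases and transversals, and proves Theorem~\ref{thm:base}. Appendix~\ref{sec:lower} contains the lower bounds, and Appendix~\ref{sec:existence} proves Theorem~\ref{thm:existence}.

\section{Preliminaries}\label{sec:prelim}

We write $r_j$ and $\spn_j$ for the rank and span functions of a matroid $M_j$, and we refer to~\cite{schrijver} for background. If $I$ is independent and $I+a$ is not, then $I+a$ contains a unique circuit. Removing any element of this circuit restores independence and does not change the span. For a vector $x$ and a set $A$, we let $x(A)=\sum_{a\in A}x_a$. The matroid polytope $P(M_j)$ consists of the vectors $x\geq0$ with $x(A)\leq r_j(A)$ for all $A$. The base polytope is the face of $P(M_j)$ on which this inequality is tight for the whole ground set.

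A coloring is \emph{proper} if each color class is independent in all of $M_1,\dots,M_k$. We use the following online model.

\begin{definition}[Online coloring with recourse]
The elements arrive one at a time, each with its list of colors, and the oracles can be queried only on elements that have arrived. After each arrival, the algorithm must present a proper coloring of these elements from their lists. A \emph{recoloring} is a change in the color of an element that arrived earlier.
\end{definition}

Given weights $w\geq0$, a set $A$ and $y>0$, we let $A^{\geq y}=\{a\in A\mid w(a)\geq y\}$. We repeatedly use that a nonnegative number $z$ equals $\int_0^\infty\mathbf{1}[z\geq y]\,dy$. For example, $w(A)=\int_0^\infty|A^{\geq y}|\,dy$.

\section{Steering the overlap of the optimal sets}\label{sec:overlap}

This section describes how to change the weights so that a prescribed element joins the optimal sets of all matroids, and it bounds what this costs.

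We work with a finite set $N$ and loopless matroids $M_1,\dots,M_k$, where $M_j$ has ground set $N_j\subseteq N$. A set $S\subseteq N$ is \emph{feasible} if $S\cap N_j$ is independent in $M_j$ for all $j$. We maintain weights $w\colon N\to\R_{\geq0}$ and, for each $j$, an independent set $\OPT_j$ of $M_j$. Initially, $w=0$ and all the sets $\OPT_j$ are empty. The \emph{overlap} is the feasible set
\[
W=\{a\in N\mid w(a)>0,\text{ and }a\in\OPT_j\text{ for all $j$ with }a\in N_j\}\enspace.
\]

\begin{definition}[Prices]
Suppose that $a\in N_j\setminus\OPT_j$ and that $\OPT_j+a$ is dependent. Then $p_j(a)$ is the smallest weight of an element other than $a$ in the circuit of $\OPT_j+a$. In all other cases, $p_j(a)=0$. The \emph{price} of $a$ is $p(a)=\sum_{j=1}^kp_j(a)$.
\end{definition}

Since the circuit is unique, every $a\in N_j\setminus\OPT_j$ and $y>0$ satisfy
\begin{equation}\label{eq:threshold}
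p_j(a)\geq y\quad\Longleftrightarrow\quad a\in\spn_j\bigl(\OPT_j^{\geq y}\bigr)\enspace.
\end{equation}
Thus, $p_j(a)$ is the weight above which $a$ is greedy-relevant in $M_j$, in the sense that the greedy algorithm would pick it when run on $\OPT_j+a$. We change the weights only through Algorithm~\ref{alg:raise}. We call $\Raise(a,z)$ \emph{valid} if $a\notin W$ and $z>p(a)$.

\begin{algorithm}[ht]
\DontPrintSemicolon
Set $w(a)=z$.\;
\For{each $j$ with $a\in N_j\setminus\OPT_j$}{
  Add $a$ to $\OPT_j$.\;
  If this creates a circuit, remove from $\OPT_j$ a lightest element of the circuit other than $a$.\;
}
\caption{$\Raise(a,z)$}\label{alg:raise}
\end{algorithm}

Note that an element removed from $\OPT_j$ keeps its weight, and that it is not removed from the other optimal sets on this account. The main result of this section lists the properties of any sequence of valid raises.

\begin{theorem}\label{thm:overlap}
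Consider a sequence of $T$ valid raises, where the $t$-th raise gives weight $z_t$ to an element whose price is $p_t$ at that moment.
\begin{enumerate}[label=(\roman*)]
\item\label{item:monotone} Each raise puts the raised element, and no other element, into $W$. It does not decrease the price of any other element.
\item\label{item:overlap} At the end of the sequence, $w(W)\geq\sum_{t=1}^T(z_t-p_t)$ and $w(N)\leq\sum_{t=1}^Tz_t$.
\item\label{item:prices} Let $x\in\R_{\geq0}^N$ and $\alpha_1,\dots,\alpha_k\geq0$ satisfy $x(A)\leq\alpha_jr_j(A)$ for all $j$ and all $A\subseteq N_j$. Then, at the end of the sequence,
\[
\sum_{a\in N}x_a\,p(a)\;\leq\;\sum_{a\in N}w(a)\sum_{j\colon a\in N_j}(\alpha_j-x_a)\enspace.
\]
\end{enumerate}
\end{theorem}

The theorem is a consequence of the next lemma. Its first part says that $\OPT_j$ is indeed a maximum weight independent set of $M_j$.

\begin{lemma}\label{lem:invariant}
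The following statements hold after any sequence of valid raises.
\begin{enumerate}[label=(\alph*)]
\item\label{item:span} For all $j$ and $y>0$, we have $\spn_j(\OPT_j^{\geq y})=\spn_j(N_j^{\geq y})$.
\item\label{item:outside} Every $b\notin W$ satisfies $p(b)\geq w(b)$. In particular, a valid raise increases the weight of the raised element.
\end{enumerate}
\end{lemma}

We first deduce the theorem, and then prove the lemma.

\begin{proof}[Lemma~\ref{lem:invariant} implies Theorem~\ref{thm:overlap}]
Consider a valid call $\Raise(a,z)$. Afterwards $a\in W$. No other element changes its weight or is added to an optimal set, so no other element enters $W$. Now let $b\in N_j-a$. If $b\in\OPT_j$ before the raise, then $p_j(b)$ was $0$. Otherwise, $b$ lies outside $\OPT_j$ both before and after the raise. By~\eqref{eq:threshold} and Lemma~\ref{lem:invariant}\ref{item:span}, at both moments $p_j(b)\geq y$ is equivalent to $b\in\spn_j(N_j^{\geq y})$. The sets $N_j^{\geq y}$ only grow, by Lemma~\ref{lem:invariant}\ref{item:outside}. This proves~\ref{item:monotone}.

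The raise removes at most one element from each $\OPT_j$, and this element has weight $p_j(a)$. Hence, the elements leaving $W$ have total weight at most $p(a)$, while $a$ enters with weight $z$. Summing over the raises gives the first inequality of~\ref{item:overlap}. The second one holds because every positive weight was assigned by some raise.

For~\ref{item:prices}, fix $j$. The elements of $\OPT_j$ have $p_j=0$, so~\eqref{eq:threshold} gives
\begin{align*}
\sum_{a\in N}x_a\,p_j(a)
&=\int_0^\infty\Bigl(x\bigl(\spn_j(\OPT_j^{\geq y})\bigr)-x\bigl(\OPT_j^{\geq y}\bigr)\Bigr)\,dy\\
&\leq\int_0^\infty\Bigl(\alpha_j\bigl|\OPT_j^{\geq y}\bigr|-x\bigl(\OPT_j^{\geq y}\bigr)\Bigr)\,dy
=\sum_{a\in\OPT_j}(\alpha_j-x_a)\,w(a)\enspace.
\end{align*}
Every $a\in N_j$ satisfies $x_a\leq\alpha_j$. We may therefore extend the last sum to all of $N_j$, and summing over $j$ completes the proof.
\end{proof}

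\subsection*{Proof of Lemma~\ref{lem:invariant}}

We first check that~\ref{item:span} implies~\ref{item:outside} at any given moment. Let $b\notin W$. There is nothing to show if $w(b)=0$. Otherwise, $b\in N_j\setminus\OPT_j$ for some $j$. With $y=w(b)$ we have $b\in N_j^{\geq y}\subseteq\spn_j(\OPT_j^{\geq y})$, and so $p_j(b)\geq w(b)$ by~\eqref{eq:threshold}.

We now prove~\ref{item:span} by induction on the number of raises. It holds initially, since all the sets involved are empty. Consider a valid call $\Raise(a,z)$, an index $j$ with $a\in N_j$, and $y>0$. The old weight of $a$ is less than $z$ by~\ref{item:outside}. The same is true of the weight $p_j(a)$ of the element removed from $\OPT_j$, if there is one. Thus, for $y>z$ neither $N_j^{\geq y}$ nor $\OPT_j^{\geq y}$ changes.

For $y\leq z$, the new set $N_j^{\geq y}$ is the union of the old one and $\{a\}$. The same holds for $\OPT_j^{\geq y}$, unless an element $b$ with $w(b)\geq y$ is removed. In that case, the whole circuit lies in $\OPT_j^{\geq y}+a$ because $b$ is its lightest element, and removing $b$ does not change the span. In both cases the two spans agree after the raise. \qed

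\section{From the overlap to a coloring}\label{sec:coloring}

We now apply the previous section to MICP. Let $E$ be the common ground set of $M_1,\dots,M_k$, and let $L(e)$ be the list of $e\in E$. The set of \emph{options} is
\[
N=\{(e,c)\mid e\in E,\ c\in L(e)\}\enspace.
\]
For $A\subseteq N$ and a color $c$, let $A_c=\{e\mid(e,c)\in A\}$. We define $\hat M_j$ as the matroid on $N$ in which $A$ is independent if every $A_c$ is independent in $M_j$. It is a direct sum of restrictions of $M_j$, and its rank function $\hat r_j$ satisfies
\begin{equation}\label{eq:density}
|A|=\sum_c|A_c|\leq\rho(M_j)\sum_cr_j(A_c)=\rho(M_j)\,\hat r_j(A)\qquad\forall A\subseteq N\enspace.
\end{equation}
The proper colorings are exactly the common independent sets of $\hat M_1,\dots,\hat M_k$ that contain one option of each element. In Algorithm~\ref{alg:color}, the prices and the overlap refer to these $k$ matroids.

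\begin{algorithm}[ht]
\DontPrintSemicolon
\For{each arriving element}{
  \While{some element $e$ that has arrived has no option in $W$}{
    Let $a$ be an option of $e$ of minimum price.\;
    $\Raise(a,\,1+2p(a))$.\;
  }
  Output the coloring $W$.\;
}
\caption{\textsc{Color}}\label{alg:color}
\end{algorithm}

\begin{restatedColoring}
Consider $k$ matroids $M_1,\dots,M_k$ on a common set of $n$ elements, and suppose that every element has a list of $C\geq4\sum_{j=1}^k(\rho(M_j)-1)+1$ colors. Then, a deterministic polynomial-time algorithm finds a proper coloring from these lists using $O(nkC\log n)$ independence queries. If the elements arrive online in adversarial order, the algorithm maintains a proper coloring with at most $n$ recolorings in total.
\end{restatedColoring}

\begin{proof}
Let $D=\sum_j(\rho(M_j)-1)$. If $D=0$, then every set is independent and any choice of colors is proper. So assume that $D>0$, and hence $C\geq2$.

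All raises of Algorithm~\ref{alg:color} are valid. By Theorem~\ref{thm:overlap}\ref{item:monotone}, the set $W$ never contains two options of the same element. Since $W$ is feasible, it is a proper coloring of the elements that have arrived whenever the inner loop ends. It remains to bound the number of raises.

\begin{claim*}
As long as at most $m$ elements have arrived, the algorithm performs at most $2m$ raises.
\end{claim*}
\begin{proof}
Consider the moment after the $T$-th raise. Let $P=\sum_{t=1}^Tp_t$ be the sum of the prices of the raised options. Since $z_t=1+2p_t$, Theorem~\ref{thm:overlap}\ref{item:overlap} yields
\begin{equation}\label{eq:colorLower}
w(W)\geq T+P\qquad\text{and}\qquad w(N)\leq T+2P\enspace.
\end{equation}
By~\eqref{eq:density}, we may apply Theorem~\ref{thm:overlap}\ref{item:prices} with $x=\mathbf 1$ and $\alpha_j=\rho(M_j)$. This gives
\begin{equation}\label{eq:colorPrices}
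\sum_{a\in N}p(a)\leq D\cdot w(N)\enspace.
\end{equation}

Let $a\in W$ be an option of the element $e$, and let $a'$ be one of the other $C-1$ options of $e$. When $a$ was last raised, it was no more expensive than $a'$. Since then $a$ has remained in $W$, because an option enters $W$ only by being raised. Hence, $a'$ has not been raised in the meantime, and its price has not dropped. It follows that $w(a)\leq1+2p(a')$ for the current price $p(a')$.

We average this inequality over $a'$ and sum over the at most $m$ options in $W$. Using~\eqref{eq:colorPrices}, then $C-1\geq4D$, and then~\eqref{eq:colorLower}, we obtain
\[
w(W)\leq m+\frac{2}{C-1}\sum_{a'\in N}p(a')\leq m+\frac{w(N)}{2}\leq m+\frac T2+P\enspace.
\]
Together with $w(W)\geq T+P$, this shows that $T\leq2m$.
\end{proof}

Thus, there are at most $2n$ raises. Exactly $n$ of them are the first raise of an option of their element, and every recoloring requires a further raise. Hence, there are at most $n$ recolorings.

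Finally, we discuss the implementation. To compute $p_j(e,c)$, keep the options of color $c$ in $\OPT_j$ sorted by decreasing weight, and find by binary search the shortest prefix that spans $e$ in $M_j$, if there is one. The last member of this prefix is a lightest element of the circuit. This takes $O(\log n)$ queries, all on elements that have arrived, and each raise needs $kC$ such searches. After $t$ raises the weights are integers bounded by $(2k+1)^t$, so they have polynomial length.
\end{proof}

\noindent\textbf{Remark:} The proof also applies to matchoids, where each $M_j$ has its own ground set $E_j\subseteq E$. Theorem~\ref{thm:overlap}\ref{item:prices} then gives~\eqref{eq:colorPrices} with $D=\max_{e}\sum_{j\colon e\in E_j}(\rho(M_j)-1)$. Hence, lists of at least $4D+1$ colors suffice, however large the total number of matroids is.

\section{A generalized framework for bases and transversals}\label{sec:general}

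In Section~\ref{sec:coloring} the overlap had to meet every class of a partition, and all options were treated alike. We now drop both restrictions. We return to the setting of Section~\ref{sec:overlap}, and fix $x\in\R_{\geq0}^N$ and $\alpha_1,\dots,\alpha_k\geq0$ with $x(A)\leq\alpha_jr_j(A)$ for all $j$ and all $A\subseteq N_j$.

\begin{definition}[Load]
The \emph{load} of an element $a\in N$ is $\lambda(a)=x_a+\sum_{j\colon a\in N_j}(\alpha_j-x_a)$.
\end{definition}

Loads are nonnegative, and Theorem~\ref{thm:overlap}\ref{item:prices} shows that after any sequence of valid raises
\begin{equation}\label{eq:load}
\sum_{a\in N}x_a\,p(a)+\sum_{a\in W}x_a\,w(a)\leq\sum_{a\in N}\lambda(a)\,w(a)\enspace.
\end{equation}

\subsection*{Bases of an arbitrary matroid}

Let $M_0$ be a further matroid on $N$, and let $c\colon N\to\R_{>0}$ be costs. We define the \emph{bid} of an element $a$ by
\[
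b(a)=\begin{cases}c(a)+2p(a)&\text{if }a\notin W\enspace,\\ w(a)&\text{if }a\in W\enspace.\end{cases}
\]

\begin{algorithm}[ht]
\DontPrintSemicolon
\While{$W$ does not span $M_0$}{
  Let $a$ be an element of $N\setminus\spn_0(W)$ of minimum bid.\;
  $\Raise(a,\,b(a))$.\;
}
\Return{$W$}.
\caption{\textsc{Base}$(c)$}\label{alg:base}
\end{algorithm}

\begin{theorem}\label{thm:generalBase}
Suppose that $x$ lies in the base polytope of $M_0$ and that $\lambda(a)\leq\frac14$ for all $a\in N$. Then, Algorithm~\ref{alg:base} returns a feasible base of $M_0$. The total cost of the raised elements, counted with multiplicity, is at most $2c^\top x$.
\end{theorem}

The next lemma takes the place of the averaging over the options of an element.

\begin{lemma}\label{lem:bids}
If $x$ lies in the base polytope of $M_0$, then $w(W)\leq\sum_{a\in N}x_a\,b(a)$ throughout the execution of Algorithm~\ref{alg:base}.
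\end{lemma}
\begin{proof}
We first observe that bids never decrease. A raise does not change the bid of the raised element, nor that of an element that stays in $W$. The bid of an element that stays outside $W$ does not decrease, by Theorem~\ref{thm:overlap}\ref{item:monotone}. An element $a$ that leaves $W$ has the new bid $c(a)+2p(a)$, which is at least $w(a)$ by Lemma~\ref{lem:invariant}\ref{item:outside}.

Fix a moment of the execution and $y>0$, and let $A=\{a\in N\mid b(a)<y\}$. Let $s_1,\dots,s_q$ be the elements of $W^{\geq y}$, in the order of their last raises. Let $W_i$ be the overlap just before the last raise of $s_i$. At that time $s_i$ had bid at least $y$, whereas every element of $A$ had bid less than $y$. By the choice of $s_i$, we have $A\subseteq\spn_0(W_i)$ and $s_i\notin\spn_0(W_i)$. Moreover, $s_1,\dots,s_{i-1}\in W_i$. Hence, $s_i$ is not spanned by $A\cup\{s_1,\dots,s_{i-1}\}$. As this holds for every $i$,
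\[
|W^{\geq y}|=q\leq r_0(N)-r_0(A)\leq x(N)-x(A)=x(\{a\in N\mid b(a)\geq y\})\enspace.
\]
The lemma follows by integrating over $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generalBase}]
All raises are valid. The set $W$ is feasible, and it stays independent in $M_0$ because the only element entering it is not spanned by it. Consider the moment after any number of raises. Let $K$ be the total cost of the raised elements, and let $P$ be the sum of their prices at the times of the raises. Theorem~\ref{thm:overlap}\ref{item:overlap} gives $w(W)\geq K+P$ and $w(N)\leq K+2P$. By Lemma~\ref{lem:bids} and~\eqref{eq:load},
\[
K+P\leq w(W)\leq c^\top x+2\sum_{a\in N}\lambda(a)\,w(a)\leq c^\top x+\frac{w(N)}2\leq c^\top x+\frac K2+P\enspace.
\]
Thus, $K\leq2c^\top x$. Since the costs are positive, the algorithm terminates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Here $N_j=N$ for all $j$, so $\lambda(a)\leq\sum_j\alpha_j\leq\frac14$. Let $r=r_0(N)=x(N)$. With unit costs, Algorithm~\ref{alg:base} makes no use of $x$, and it stops after at most $2r$ raises.

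Now let $x$ and nonnegative costs $c$ be given. If $c^\top x=0$, we run the unit-cost algorithm on the support of $x$. Otherwise, we add $\delta=\varepsilon\,c^\top x/(2r)$ to every cost. The returned base then costs at most $2(c^\top x+\delta r)=(2+\varepsilon)\,c^\top x$, and the number of raises is at most $(2+\varepsilon)\,c^\top x/\delta=O(r/\varepsilon)$. After $t$ raises, every weight is a nonnegative integer combination of the costs whose coefficients sum to at most $(2k+1)^t$. So all numbers have polynomial length.
\end{proof}

\subsection*{Transversals under an average condition}

When $M_0$ is a partition matroid, we can tolerate elements of high load by taking the load into account in the choice of the raised element.

\begin{theorem}\label{thm:average}
Let $V_1,\dots,V_n$ be a partition of $N$ such that $x(V_i)=1$ and $\sum_{a\in V_i}x_a\lambda(a)\leq\frac14$ for all $i$. Given $x$ and $\alpha_1,\dots,\alpha_k$, a feasible set with one element from each class can be found with at most $2n$ raises.
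\end{theorem}
\begin{proof}
As long as some class $V_i$ is disjoint from $W$, we let $\pi=\sum_{a\in V_i}x_a\,p(a)$ and $z=1+2\pi$. We then call $\Raise(a,z)$ for an element $a\in V_i$ that minimizes $p(a)+2\lambda(a)z$. The minimum is at most the average with respect to $x$, so
\[
p(a)+2\lambda(a)z\leq\pi+\frac z2=z-\frac12\enspace.
\]
In particular, the raise is valid. Suppose that $a_1,\dots,a_T$ have been raised. By Theorem~\ref{thm:overlap}\ref{item:overlap},
\[
w(W)\geq\frac T2+2\sum_{t=1}^T\lambda(a_t)z_t\geq\frac T2+2\sum_{a\in N}\lambda(a)\,w(a)\enspace.
\]

On the other hand, $W$ contains at most one element of each class. Let $a\in W\cap V_i$. When $a$ was last raised, its price was less than its current weight, and the prices of the other elements of $V_i$ have not dropped since then. Hence,
\[
w(a)\leq1+2x_a\,w(a)+2\sum_{a'\in V_i-a}x_{a'}\,p(a')\enspace.
\]
Summing over $a\in W$ and using~\eqref{eq:load}, we get $w(W)\leq n+2\sum_{a\in N}\lambda(a)\,w(a)$. The two bounds on $w(W)$ imply $T\leq2n$.
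\end{proof}

\noindent\textbf{Remark:} The constant $\frac14$ in Theorem~\ref{thm:average} cannot be increased. For every $\delta>0$ and all large $t$, Groenland et al.~\cite{gktw} construct a graph with a partition of its vertices into classes of size at least $t$, such that the average degree in each class is at most $(\frac14+\delta)t$ and no independent set meets every class. Let $x$ be uniform on each class. For each edge $uv$, take the rank one uniform matroid on $\{u,v\}$ with $\alpha_{uv}=x_u+x_v$. Then $\lambda(u)\leq(1+\deg u)/t$, so the average load of each class is at most $\frac14+\delta+\frac1t$.

\begin{thebibliography}{99}\small

\bibitem{akko} D.~Abdolazimi, A.~R. Karlin, N.~Klein, and S.~Oveis Gharan. Matroid partition property and the secretary problem. In \emph{ITCS}, 2023.

\bibitem{aharoni_berger} R.~Aharoni and E.~Berger. The intersection of a matroid and a simplicial complex. \emph{Transactions of the AMS}, 358, 2006.

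\bibitem{abgk} R.~Aharoni, E.~Berger, H.~Guo, and D.~Kotlar. Coloring, list coloring, and fractional coloring in intersections of matroids. \emph{Combinatorica}, 2025.

\bibitem{abm} R.~Aharoni, E.~Berger, and R.~Meshulam. Eigenvalues and homology of flag complexes and vector representations of graphs. \emph{Geometric and Functional Analysis}, 15, 2005.

\bibitem{aharoni_haxell} R.~Aharoni and P.~Haxell. Hall's theorem for hypergraphs. \emph{Journal of Graph Theory}, 35, 2000.

\bibitem{annamalai} C.~Annamalai. Finding perfect matchings in bipartite hypergraphs. In \emph{SODA}, 2016.

\bibitem{ampsz} S.~Arndt, B.~Moseley, K.~Pruhs, C.~Swamy, and M.~Zlatin. Approximation algorithms for matroid-intersection coloring with applications to Rota's basis conjecture. Preprint, 2026.

\bibitem{ampz} S.~Arndt, B.~Moseley, K.~Pruhs, and M.~Zlatin. Efficiently coloring the intersection of a general matroid and partition matroids. Preprint, 2025.

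\bibitem{badanidiyuru} A.~Badanidiyuru Varadaraja. Buyback problem: approximate matroid intersection with cancellation costs. In \emph{ICALP}, 2011.

\bibitem{berczi_schwarcz} K.~B\'erczi and T.~Schwarcz. Complexity of packing common bases in matroids. \emph{Mathematical Programming}, 188, 2021.

\bibitem{bsy} K.~B\'erczi, T.~Schwarcz, and Y.~Yamaguchi. List coloring of two matroids through reduction to partition matroids. \emph{SIAM Journal on Discrete Mathematics}, 35, 2021.

\bibitem{berger_guo} E.~Berger and H.~Guo. Coloring the intersection of two matroids. \emph{Proceedings of the AMS}, 2025.

\bibitem{blikstad_tu} J.~Blikstad and T.-W. Tu. Efficient matroid intersection via a batch-update auction algorithm. In \emph{SOSA}, 2025.

\bibitem{chakrabarti_kale} A.~Chakrabarti and S.~Kale. Submodular maximization meets streaming: matchings, matroids, and more. \emph{Mathematical Programming}, 154, 2015.

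\bibitem{edmonds} J.~Edmonds. Minimum partition of a matroid into independent subsets. \emph{Journal of Research of the National Bureau of Standards}, 69B, 1965.

\bibitem{feigenbaum} J.~Feigenbaum, S.~Kannan, A.~McGregor, S.~Suri, and J.~Zhang. On graph problems in a semi-streaming model. \emph{Theoretical Computer Science}, 348, 2005.

\bibitem{fsz} M.~Feldman, O.~Svensson, and R.~Zenklusen. A framework for the secretary problem on the intersection of matroids. Preprint, 2017. Also in \emph{SODA}, 2018.

\bibitem{gjs} P.~Garg, L.~Jordan, and O.~Svensson. Semi-streaming algorithms for submodular matroid intersection. In \emph{IPCO}, 2021.

\bibitem{graf_haxell} A.~Graf and P.~Haxell. Finding independent transversals efficiently. \emph{Combinatorics, Probability and Computing}, 29, 2020.

\bibitem{gktw} C.~Groenland, T.~Kaiser, O.~Treffers, and M.~Wales. Graphs of low average degree without independent transversals. \emph{Journal of Graph Theory}, 102, 2023.

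\bibitem{imp} S.~Im, B.~Moseley, and K.~Pruhs. The matroid intersection cover problem. \emph{Operations Research Letters}, 49, 2021.

\bibitem{krs} W.~Kook, V.~Reiner, and D.~Stanton. Combinatorial Laplacians of matroid complexes. \emph{Journal of the AMS}, 13, 2000.

\bibitem{lmp} M.~Leichter, B.~Moseley, and K.~Pruhs. On the impossibility of decomposing binary matroids. \emph{Operations Research Letters}, 50, 2022.

\bibitem{lew} A.~Lew. The spectral gaps of generalized flag complexes and a geometric Hall-type theorem. \emph{International Mathematics Research Notices}, 2020.

\bibitem{losz} A.~Linhares, N.~Olver, C.~Swamy, and R.~Zenklusen. Approximate multi-matroid intersection via iterative refinement. \emph{Mathematical Programming}, 183, 2020.

\bibitem{mnv} C.~MacRury, P.~Nuti, and J.~Vondr\'ak. Prophet inequalities and online contention resolution for matchoids. arXiv:2609.20939, 2026.

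\bibitem{meshulam} R.~Meshulam. The clique complex and hypergraph matching. \emph{Combinatorica}, 21, 2001.

\bibitem{schrijver} A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.

\bibitem{singla} S.~Singla. The matroid secretary conjecture is true. arXiv:2609.14555, 2026.

\bibitem{wanless_wood} I.~M. Wanless and D.~R. Wood. A general framework for hypergraph coloring. \emph{SIAM Journal on Discrete Mathematics}, 36, 2022.

\bibitem{zuckerman} D.~Zuckerman. Linear degree extractors and the inapproximability of max clique and chromatic number. \emph{Theory of Computing}, 3, 2007.

\end{thebibliography}

\appendix

\section{Lower bounds from partition matroids}\label{sec:lower}

The two constructions in this appendix are standard, and we include them for completeness.

\paragraph{Affine planes.}
Let $q$ be a prime power, and let $E$ consist of the $q^2$ points of an affine plane of order $q$. Each of the $k=q+1$ parallel classes defines a partition matroid $M_j$, whose independent sets contain at most one point from each line of the class. We have $\rho(M_j)=\chi(M_j)=q$. Any two points lie on a common line, so a proper coloring needs
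\[
q^2=1+\sum_{j=1}^k\bigl(\rho(M_j)-1\bigr)=(k-1)\chimax
\]
colors.

\paragraph{Graph coloring.}
Consider a graph on the vertex set $\{1,\dots,n\}$. For each $j\in\{1,\dots,n\}$, the edges $uv$ with $u+v\equiv j\pmod n$ form a matching. The vertex sets that contain no edge of this matching are the independent sets of a partition matroid. The proper colorings of these $k=n$ matroids are exactly the proper vertex colorings of the graph. It is NP-hard to approximate the chromatic number within $n^{1-\delta}$ for any $\delta>0$~\cite{zuckerman}, so the same holds for approximating MICP within $k^{1-\delta}$.

\section{The existential bound}\label{sec:existence}

In this appendix we prove Theorem~\ref{thm:existence}. For a simplicial complex $X$ and a set $V$ of its vertices, $X[V]$ denotes the induced subcomplex, and $\tilde H_i$ denotes reduced homology with real coefficients. We use the homological form of Hall's theorem.

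\begin{theorem}[Aharoni and Haxell~\cite{aharoni_haxell}, Meshulam~\cite{meshulam}]\label{thm:hall}
Let $X$ be a simplicial complex whose vertex set is partitioned into $V_1,\dots,V_n$. Suppose that $\tilde H_i(X[\bigcup_{h\in I}V_h])=0$ for every nonempty $I\subseteq\{1,\dots,n\}$ and all $-1\leq i\leq|I|-2$. Then, $X$ has a face with exactly one vertex in each $V_h$.
\end{theorem}

Its hypothesis is verified by the following lemma.

\begin{lemma}\label{lem:homology}
Let $M_1,\dots,M_k$ be loopless matroids on a common ground set $V$, and let $X$ be the complex of their common independent sets. If $s\geq0$ is an integer with $|V|>s\sum_{j=1}^k\rho(M_j)$, then $\tilde H_{s-1}(X)=0$.
\end{lemma}
\begin{proof}
Order $V$, and identify real chains on the subsets of $V$ with elements of the exterior algebra of $\R^V$. We take the monomials $e_\sigma$, for $\sigma\subseteq V$, as an orthonormal basis, and write $\varphi_\sigma$ for the coefficient of $e_\sigma$ in $\varphi$. For $U\subseteq V$, let $d_U\varphi=(\sum_{v\in U}e_v)\wedge\varphi$, and let $\partial_U$ be the adjoint of $d_U$. Then $\partial_V$ is the augmented boundary operator. The usual relation between the wedge product with a vector and contraction by it reads $\partial_Ud_U+d_U\partial_U=|U|\cdot\mathrm{Id}$. Hence,
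\begin{equation}\label{eq:clifford}
\|d_U\varphi\|^2+\|\partial_U\varphi\|^2=|U|\cdot\|\varphi\|^2\enspace.
\end{equation}

Suppose that $\tilde H_{s-1}(X)\neq0$. Then there is a cycle $\varphi\neq0$, supported on the faces of $X$ of cardinality $s$, that is orthogonal to all boundaries of $X$. This means that $\partial_V\varphi=0$ and that $(d_V\varphi)_\tau=0$ for every $\tau\in X$. Every set outside $X$ is dependent in some $M_j$, so~\eqref{eq:clifford} gives
\begin{equation}\label{eq:union}
|V|\cdot\|\varphi\|^2=\|d_V\varphi\|^2\leq\sum_{j=1}^k\ \sum_{\tau\text{ dependent in }M_j}(d_V\varphi)_\tau^2\enspace.
\end{equation}

Fix $j$. For each flat $F$ of $M_j$ of rank $s$, let $\varphi^F$ be the part of $\varphi$ supported on the sets whose span in $M_j$ is $F$. These parts have disjoint supports, and they sum to $\varphi$. Let $\tau$ be dependent in $M_j$ with $(d_V\varphi)_\tau\neq0$. Then $|\tau|=s+1$, and $\tau$ contains an independent set of cardinality $s$. So $F=\spn_j(\tau)$ has rank $s$, and every subset of $\tau$ in the support of $\varphi$ spans $F$. Therefore, $(d_V\varphi)_\tau=(d_F\varphi^F)_\tau$. Using~\eqref{eq:clifford} once more, together with $|F|\leq s\rho(M_j)$, we obtain
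\[
\sum_{\tau\text{ dependent in }M_j}(d_V\varphi)_\tau^2\leq\sum_F\|d_F\varphi^F\|^2\leq\sum_F|F|\cdot\|\varphi^F\|^2\leq s\rho(M_j)\cdot\|\varphi\|^2\enspace.
\]
Plugging this into~\eqref{eq:union} yields $|V|\leq s\sum_j\rho(M_j)$, a contradiction.
\end{proof}

\begin{restatedExistence}
Consider $k$ matroids $M_1,\dots,M_k$ on a common ground set. If every element has a list of at least $\sum_{j=1}^k\rho(M_j)$ colors, then there is a proper coloring from these lists. In particular, $\sum_{j=1}^k\chi(M_j)\leq k\chimax$ colors suffice.
\end{restatedExistence}
\begin{proof}
Let $X$ be the complex of common independent sets of the matroids $\hat M_1,\dots,\hat M_k$ from Section~\ref{sec:coloring}, and partition the options according to their elements. Consider a nonempty set $I$ of elements, and let $V$ be the set of their options. By~\eqref{eq:density}, the restriction of $\hat M_j$ to $V$ has density at most $\rho(M_j)$. Moreover,
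\[
|V|\geq|I|\sum_{j=1}^k\rho(M_j)>s\sum_{j=1}^k\rho(M_j)\qquad\text{for all }0\leq s\leq|I|-1\enspace.
\]
Lemma~\ref{lem:homology} thus gives $\tilde H_i(X[V])=0$ for all $-1\leq i\leq|I|-2$. By Theorem~\ref{thm:hall}, some face of $X$ contains exactly one option of each element, and this face is a proper coloring. The last statement follows from $\rho(M_j)\leq\chi(M_j)$.
\end{proof}

\end{document}
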